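\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Tm}{T_{\max}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Transient blow-up for the Keller--Segel system]
{Energy--dissipation estimates and transient blow-up for the
three-dimensional Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
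We show that singularities of the fully parabolic Keller--Segel system
\[
 u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+u
\]
can heal. In every smooth bounded domain of $\mathbb R^3$, and near every
smooth positive datum, there are smooth data of the same mass whose solutions
blow up in finite time, continue as mass-preserving weak solutions, and become
smooth again. This can happen any prescribed number of times.
Consequently, the maximal existence time is a discontinuous function of the
data. For small mass, every solution on the boundary of the basin of the
constant state blows up and heals.

The main tool is an energy--dissipation inequality which needs no symmetry
and requires the local mass to be small only above a fixed length scale.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with continuation beyond blow-up for the chemotaxis system
\cite{KS}
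\begin{equation}\label{KS}
\begin{cases}
 u_t=\Delta u-\nabla\cdot(u\nabla v)&\text{for }x\in\Omega,\ t>0,\\
 v_t=\Delta v-v+u&\text{for }x\in\Omega,\ t>0,\\
 \partial_\nu u=\partial_\nu v=0&\text{for }x\in\partial\Omega,\ t>0,\\
 (u,v)(x,0)=(u_0,v_0)(x)&\text{for }x\in\Omega,
\end{cases}
\end{equation}
in a smooth bounded domain $\Omega\subset\mathbb R^3$. Here $u$ is the density
of cells and $v$ is the concentration of a signal that they produce. The mass
$m=\int_\Omega u_0$ is conserved. Classical solutions satisfy the identity
$\F'=-\D$ \cite{NSY}, where
\begin{align*}
 \F(u,v)&=\int_\Omega u\ln u-\int_\Omega uv
          +\frac12\int_\Omega\bigl(|\nabla v|^2+v^2\bigr),\\
 \D(u,v)&=\int_\Omega|\Delta v-v+u|^2+\int_\Omega u|\nabla(\ln u-v)|^2.
\end{align*}

Small data produce global solutions that tend to a constant
\cite{W10,Cao}. Herrero--Vel\'azquez \cite{HV} constructed radial finite-time
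blow-up in a disk. In balls of dimension at least three, Winkler \cite{W13}
bounded $-\F$ by a sublinear power of $\D$ for radial pairs. He deduced that
radial data of low energy blow up in finite time, and that blow-up data are
dense among radial data. See Lin--Zhang \cite{LZ} for a recent radial energy
criterion. These results do not address what happens after the blow-up time.

Continuation has been studied for the parabolic--elliptic simplification of
\eqref{KS}. In the plane, solutions extend as measures that carry Dirac masses
\cite{DS,LSV}. In higher dimensions, Fl\"uchter \cite{Flu} obtained radial
continuations in which a Dirac mass grows until it has absorbed all cells.

Other behavior is known for $u_t=\Delta u+u^p$ with supercritical $p$.
Ni--Sacks--Tavantzis \cite{NST} constructed unbounded global weak solutions as
limits of decaying ones. Such threshold solutions may blow up in finite time
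and then regain smoothness \cite{GV,FMP,CDZ}, even repeatedly \cite{Miz}.
The blow-up time is then discontinuous in the data, in contrast to the
subcritical case \cite{Qui}. This theory rests on comparison, intersection
numbers, or the Giga--Kohn monotonicity formula, none of which is available for
\eqref{KS} in a general domain.

We ask whether a solution of \eqref{KS} can become smooth again after blowing
up, and whether its maximal existence time depends continuously on the data.
To our knowledge both questions have been open, even for radial solutions.
We answer the first positively and the second negatively.

\subsection*{An energy--dissipation inequality without symmetry}

Let $\mathcal S$ be the class of positive pairs $(u,v)\in C^\infty(\bar\Omega)^2$
with $\partial_\nu v=0$ on $\partial\Omega$. We write $B_r(x)$ for the
intersection of $\Omega$ with the ball of center $x$ and radius $r$, and
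measure the local mass by
\begin{equation}\label{defN}
 \N(\rho)=\sup_{x\in\bar\Omega,\ r\ge\rho}
 \Bigl(\frac\rho r\Bigr)^{1/2}\,\frac1r\int_{B_r(x)}u .
\end{equation}

\begin{proposition}\label{prop:static}
There exist $\varepsilon_0,R_0>0$, depending only on $\Omega$, with the following
property. Let $R\in(0,R_0]$, and let $(u,v)\in\mathcal S$ have mass $m$ and
satisfy $\N(R)\le\varepsilon_0$. Then
\begin{equation}\label{ED}
 \int_\Omega u\ln(1+u)+\|v\|_{H^1}^2\le C_R\bigl(1+\D(u,v)\bigr).
\end{equation}
If in addition $R\bigl(m^2+\D(u,v)\bigr)\le\varepsilon_0$, then
\begin{equation}\label{REG}
 \|\sqrt u\|_{H^1}+\|v\|_{H^2}\le C_R .
\end{equation}
The constant $C_R$ depends only on $R$ and $\Omega$.
\end{proposition}

\begin{remark}
The condition on $\N(R)$ does not see concentration at scales much smaller than
$R$. It can therefore be verified from weak information alone, also near a
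singular time. The proof starts from the Pohozaev identity, as does Da Lio's
partial regularity theory for the Liouville equation in dimension three
\cite{DaLio}. Applying \eqref{REG} at a time of moderate dissipation follows
Leray's argument for eventual regularity \cite{Leray}.
\end{remark}

\subsection*{Main results}

Let $\Y=L^2(\Omega)\times W^{1,4}(\Omega)$, and let $\X_m$ be the set of
nonnegative pairs in $\Y$ with cell mass $m>0$. For $z\in\X_m$ we denote the
classical solution by $\Phi_tz$ and its maximal existence time by $\Tm(z)$.

A \emph{weak solution} on $[0,T]$ is a nonnegative pair such that
\[
 u\in L^\infty(0,T;L^1),\qquad \ln(1+u),\,v\in L^2(0,T;H^1),\qquad
 v_t\in L^2(\Omega\times(0,T)),
\]
and such that the following two conditions hold. First, with
$\nabla u:=(1+u)\nabla\ln(1+u)$, we have $\nabla u-u\nabla v=\sqrt u\,g$ for some
$g\in L^2(\Omega\times(0,T))$. Second,
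\begin{align*}
 \iint u\varphi_t+\int_\Omega u_0\varphi(\cdot,0)
   &=\iint(\nabla u-u\nabla v)\cdot\nabla\varphi,\\
 \iint v\varphi_t+\int_\Omega v_0\varphi(\cdot,0)
   &=\iint\bigl(\nabla v\cdot\nabla\varphi+(v-u)\varphi\bigr)
\end{align*}
for all $\varphi\in C^1(\bar\Omega\times[0,T])$ vanishing at $t=T$. Thus weak
solutions conserve mass and have finite total dissipation. The use of
$\ln(1+u)$ is as in \cite{W15}.

\begin{theorem}\label{thm:main}
Let $\bar z\in\mathcal S$, $k\in\mathbb N$, $0<\varepsilon<T<\Tm(\bar z)$,
$p\in[1,\frac32)$ and $q\in[1,3)$. There exist $z\in\mathcal S$ with the same mass
as $\bar z$ and with $\|z-\bar z\|_{L^p\times W^{1,q}}<\varepsilon$, a weak
solution $(u,v)$ on $[0,T]$ with datum $z$, and times
\[
 0=t_0<T_1<t_1<\dots<T_k<t_k<\varepsilon
\]
with the following properties.
\begin{enumerate}
\item[(i)] For $i=1,\dots,k$, the solution is classical on $(t_{i-1},T_i)$ and
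$\limsup_{t\nearrow T_i}\|u(t)\|_2=\infty$. Moreover, $T_1=\Tm(z)$.
\item[(ii)] The solution is classical on $(t_k,T]$, and
$\|(u,v)(t)-\Phi_t\bar z\|_{C^2(\bar\Omega)}<\varepsilon$ for $t\in[\varepsilon,T]$.
\item[(iii)] The solution is the limit in $L^1(\Omega\times(0,T))^2$ of classical
solutions on $[0,T]$ whose data converge to $z$ in $C^\infty(\bar\Omega)^2$.
In particular, $\Tm$ is discontinuous at $z$.
\end{enumerate}
\end{theorem}

Let $\mu_1$ be the first positive Neumann eigenvalue of $-\Delta$, and let
$c_m=(m/|\Omega|,m/|\Omega|)$ be the constant state.

\begin{corollary}\label{cor}
Let $0<m<(1+\mu_1)|\Omega|$ and $k\in\mathbb N$. There is a global weak solution with
smooth positive data of mass $m$ that blows up and recovers smoothness $k$
times, is eventually classical, and converges to $c_m$. Its datum is a
$C^\infty$ limit of data with global classical solutions.
\end{corollary}

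For small mass we can describe the whole boundary of the basin
\[
 \mathcal B_m=\{z\in\X_m:\ \Tm(z)=\infty,\ \Phi_tz\to c_m\text{ in }\Y\}.
\]

\begin{theorem}\label{thm:small}
There is $m_0=m_0(\Omega)>0$ such that, for $m\in(0,m_0]$, the boundary of
$\mathcal B_m$ in $\X_m$ is nonempty. Every $z$ in this boundary satisfies
\[
 \Tm(z)\le t_*:=1+m^{-2}\bigl(\F(z)-\F(c_m)\bigr).
\]
Its solution extends to a global weak solution which is classical for $t>t_*$
and converges to $c_m$.
\end{theorem}

\begin{remark}
By the smallness result of \cite{Cao}, Theorem~\ref{thm:main} fails for
$(p,q)=(\frac32,3)$ when $\bar z$ is a small constant. We do not prove that the
continuation is unique, or that smoothness returns immediately after $T_i$.
Our argument is restricted to dimension three, where the dissipation is
subcritical under scaling.
\end{remark}

Section~\ref{sec:static} proves Proposition~\ref{prop:static}.
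Section~\ref{sec:recovery} turns it into a recovery estimate for solutions, and
Section~\ref{sec:pert} constructs concentrating perturbations.
Section~\ref{sec:threshold} combines the two in a threshold argument and proves
the main results. Appendix~\ref{app} contains the passage to weak solutions.

\section{The energy--dissipation inequality}\label{sec:static}

Fix $(u,v)\in\mathcal S$ with mass $m$. In this section, $C$ and the constants implied
by $\lesssim$ depend only on $\Omega$. Let $A=-\Delta+1$ with Neumann boundary
conditions. Its Green function satisfies
\begin{equation}\label{green}
 0\le G(x,y)\lesssim|x-y|^{-1},\qquad|\nabla_xG(x,y)|\lesssim|x-y|^{-2}.
\end{equation}
Define $f$ and $g$ by
\begin{equation}\label{fg}
 -\Delta v=u+f,\qquad\nabla u-u\nabla v=\sqrt u\,g .
\end{equation}
Then $\D=\|f+v\|_2^2+\|g\|_2^2$ and $v=A^{-1}u+A^{-1}(f+v)$. By \eqref{green},
$\|v\|_2\lesssim m+\sqrt\D$, and hence
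\begin{equation}\label{Lam}
 \Lambda:=\|f\|_2+\|f+v\|_2+\|g\|_2\lesssim m+\sqrt\D .
\end{equation}
For $x\in\bar\Omega$ and $r>0$ put
\[
 d(x,r)=\frac1r\int_{B_r(x)}u,\qquad
 \Theta(x,r)=\frac1r\int_{B_r(x)}|\nabla v|^2,
\]
and let $d(r)$ and $\Theta(r)$ be their suprema over $x$. By covering,
$d(2r)\lesssim d(r)$ and $\Theta(2r)\lesssim\Theta(r)$. The rescaling
$(u,v)\mapsto(\rho^2u(\rho\,\cdot),v(\rho\,\cdot))$ preserves the form of \eqref{fg}, and it
preserves $d$ and $\Theta$ at corresponding radii. It multiplies $\|f\|_2^2$ and
$\|g\|_2^2$ by $\rho$.

The central step bounds the local signal energy by a small multiple of the
local mass.

\begin{lemma}\label{lem:key}
There is $R_0>0$ such that, for every $\eta\in(0,1)$, one can find
$\varepsilon(\eta)>0$ with
\[
 \Theta(\rho)\le\eta\,\N(\rho)+C\rho\Lambda^2
 \quad\text{whenever }\rho\le R_0\text{ and }\N(\rho)\le\varepsilon(\eta).
\]
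\end{lemma}

We prepare its proof with two comparisons between scales.

\begin{lemma}\label{lem:scales}
There is $R_0>0$ such that, for $x\in\bar\Omega$ and $0<\ell\le R\le R_0$,
\begin{equation}\label{monE}
 \Theta(x,\ell)\lesssim\Theta(R)+\int_\ell^{16R}d(x,r)\frac{\dd r}r+R\Lambda^2 .
\end{equation}
If moreover $\ell\ge\theta R$ for some $\theta\in(0,1)$, then
\begin{equation}\label{monM}
 d(\ell)\le C(\ell/R)^2d(R)+C_\theta\bigl(\Theta(R)+R\,d(R)+R\Lambda^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be a smooth vector field tangent to $\partial\Omega$. Multiplying the second
equation in \eqref{fg} by $X$, inserting $u=-\Delta v-f$, and integrating by parts,
we obtain
\begin{equation}\label{poh}
 \int_\Omega\Bigl(\frac12|\nabla v|^2-u\Bigr)\dv X-\int_\Omega DX\,\nabla v\cdot\nabla v
 =\int_\Omega X\cdot(\sqrt u\,g-f\nabla v).
\end{equation}

Suppose first that either $x\in\partial\Omega$, or that we consider only radii
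$r\le\frac12\operatorname{dist}(x,\partial\Omega)$. Near $x$ there is a field $\xi$,
tangent to $\partial\Omega$, with $\xi(x)=0$ and $D\xi(y)=I+O(|y-x|)$. In the interior
case take $\xi=y-x$. In the boundary case take the image of the radial field under
a chart that flattens the boundary.

Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. With $s=|y-x|/r$, set
\[
 e(r)=\int_\Omega\varphi(s)|\nabla v|^2,\quad M(r)=\int_\Omega\varphi(s)u,\quad
 P(r)=-\int_\Omega s\varphi'(s)\Bigl(\frac{y-x}{|y-x|}\cdot\nabla v\Bigr)^2\ge0 .
\]
Abbreviate $\Theta_r=\Theta(x,2r)$ and $d_r=d(x,2r)$. For $X=\varphi(s)\xi$, identity
\eqref{poh} yields
\begin{equation}\label{poh2}
 \Bigl|\frac{e-re'}2+P-(3M-rM')\Bigr|
 \lesssim r^2(\Theta_r+d_r)+r^{3/2}\Lambda(\Theta_r+d_r)^{1/2}.
\end{equation}
We also have $e+r|e'|+P\lesssim r\Theta_r$ and $M+r|M'|\lesssim rd_r$.

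Dropping $P$ in \eqref{poh2} gives
\[
 -\Bigl(\frac er\Bigr)'\lesssim\frac{d_r}r+\Theta_r+\Lambda^2+\Lambda\sqrt{\Theta_r/r}.
\]
Integrate from any radius in $[\ell,R]$ up to $R$. Then
$S=\sup_{\ell\le r\le2R}\Theta(x,r)$ satisfies
\[
 S\lesssim\Theta(x,2R)+\int_\ell^{2R}d(x,r)\frac{\dd r}r+RS+R\Lambda^2+\Lambda\sqrt{RS}.
\]
For small $R_0$ the terms containing $S$ can be absorbed. This gives \eqref{monE}
for such centers, with upper limit $2R$ in the integral.

Since $(M/r^3)'=-(3M-rM')/r^4$, estimate \eqref{poh2} also gives
\[
 \Bigl|\Bigl(\frac M{r^3}\Bigr)'\Bigr|\le\frac{C_\theta}{R^3}
 \Bigl(\Theta(R)+R\,d(R)+\sqrt R\,\Lambda\bigl(\Theta(R)+d(R)\bigr)^{1/2}\Bigr)
 \quad\text{for }\theta R\le r\le4R .
\]
Integration and Young's inequality bound $d(x,\ell)$ as in \eqref{monM}.

It remains to treat centers with $0<b=\operatorname{dist}(x,\partial\Omega)<2R$.
If $\ell<b/2$, first apply the interior estimates between the radii $\ell$ and $b/2$.
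Let $x'$ be a nearest boundary point and $\ell'=\max\{\ell,b\}$. Then
$B_{\ell'}(x)\subset B_{2\ell'}(x')$, and $d(x',r)\le2d(x,2r)$ for $r\ge b$.
Applying the boundary estimates at $x'$ between $2\ell'$ and $4R$ completes the proof.
\end{proof}

The signal energy in turn controls the local entropy and the local
self-interaction.

\begin{lemma}\label{lem:local}
For $x\in\bar\Omega$ and $r>0$,
\begin{gather}
 \frac1r\int_{B_r(x)}u\ln(1+r^2u)\lesssim\Theta(r)+d(r)+r\Lambda^2,\label{ent}\\
 \iint_{B_r(x)^2}\frac{u(y)u(y')}{|y-y'|}\dd y\dd y'
 \lesssim r\bigl(\Theta(x,2r)+r\Lambda^2\bigr).\label{self}
\end{gather}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $\zeta$ be a cutoff equal to $1$ on $B_1(x)$ and
vanishing outside $B_2(x)$. The function $W=\ln(1+u)$ satisfies $W^2\le u$ and, by
\eqref{fg},
\begin{equation}\label{gradW}
 \nabla W=\frac{u\nabla v+\sqrt u\,g}{1+u},\qquad|\nabla W|\le|\nabla v|+|g|.
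\end{equation}
Testing $-\Delta v=u+f$ with $\zeta^2W$ proves \eqref{ent}.

Let $w\ge0$ be the Newtonian potential of $u\mathbf 1_{B_1(x)}$ in $\mathbb R^3$.
Testing with $\zeta w$ and using the Sobolev inequality gives
\[
 \|\nabla w\|_{L^2(\mathbb R^3)}^2\le\int_\Omega u\zeta w
 \lesssim\bigl(\|\nabla v\|_{L^2(B_2(x))}+\|f\|_2\bigr)\|\nabla w\|_{L^2(\mathbb R^3)},
\]
which proves \eqref{self}.
\end{proof}

We now split the interaction at a threshold for the local mass, and then
average over the threshold.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Fix $x_0\in\bar\Omega$ and decompose
\[
 v=A^{-1}\bigl(u\mathbf 1_{B_{2\rho}(x_0)}\bigr)
   +A^{-1}\bigl(u\mathbf 1_{\Omega\setminus B_{2\rho}(x_0)}\bigr)+A^{-1}(f+v).
\]
For the first term we use $\|\nabla A^{-1}n\|_2^2\le\int nA^{-1}n$ and
\eqref{green}. On $B_\rho(x_0)$, the gradient of the second term is at most
$C\int_\rho^\infty d(r)r^{-2}\dd r\lesssim\N(\rho)/\rho$. The gradient of the third is
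bounded in $L^6$ by $C\Lambda$.

From now on we rescale so that $\rho=1$. We write $\Theta$, $\N$, $\Lambda^2$ for the
former $\Theta(\rho)$, $\N(\rho)$, $\rho\Lambda^2$, and $B_r$ for $B_r(x_0)$.
Let $\kappa_0\in(0,\frac1{10})$ and $R=\kappa_0^2$, and assume that
$\N\le\kappa_0^4$. Separating the distances below and above $R/2$ gives
\begin{equation}\label{ThetaI}
 \Theta(x_0,1)\lesssim I+\frac{\N^2}R+\Lambda^2,\qquad
 I=\int_{B_2}u(y)\int_0^Rd(y,r)\frac{\dd r}r\dd y .
\end{equation}

\emph{Step 1: splitting at a threshold.} For $\kappa\in[\kappa_0,1]$ set
\[
 S(\kappa)=\int_{B_3}u(y)\int_0^{32R}d(y,r)\,
 \mathbf 1_{\{d(y,r)\le2\kappa\}}\frac{\dd r}r\dd y .
\]
We claim that
\begin{equation}\label{claim}
 I\lesssim\frac{S(\kappa)}\kappa+\kappa_0\Theta+\Lambda^2 .
\end{equation}
For $y\in B_2$ let $r(y)$ be the supremum of all $r\le1$ with $d(y,r)>\kappa$, and
let $r(y)=0$ if there is none. Since $d(y,r)\le\N/r$, we have $r(y)\le\kappa_0^3$.
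Also $d(y,r)\le\kappa$ for $r(y)<r\le1$, and $d(y,r(y))=\kappa$ if $r(y)>0$.
The radii $r>r(y)$ thus contribute at most $S(\kappa)$ to $I$.

By Vitali's lemma there are disjoint balls $B_{r_i}(x_i)$, with $r_i=r(x_i)$, such that
each $B_{r(y)}(y)$ lies in some $B_{5r_i}(x_i)$. They satisfy
\begin{equation}\label{radii}
 r_i=\frac1\kappa\int_{B_{r_i}(x_i)}u,\qquad
 \sum_ir_i\lesssim\frac\N\kappa\le\kappa_0^3 .
\end{equation}
Note that $10r_i\le R$ and $\Theta(R)\le\Theta/R$. By \eqref{self} and \eqref{monE}, the
radii $r\le r(y)$ contribute at most
\[
 \sum_i\iint_{B_{5r_i}(x_i)^2}\frac{u(y)u(y')}{|y-y'|}
 \lesssim\sum_ir_i\Bigl(\frac\Theta R+\Lambda^2
   +\int_{r_i}^{16R}d(x_i,r)\frac{\dd r}r\Bigr).
\]
By \eqref{radii}, the first two terms sum to at most $C(\kappa_0\Theta+\Lambda^2)$.
For $y\in B_{r_i}(x_i)$ and $r_i\le r\le16R$ we have
\[
 d(x_i,r)\le2d(y,2r),\qquad d(y,2r)\le\tfrac32d(x_i,3r)\le2\kappa .
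\]
Using the formula for $r_i$ in \eqref{radii} and disjointness, we see that the last
terms sum to at most $CS(\kappa)/\kappa$. This proves \eqref{claim}.

\emph{Step 2: averaging over the threshold.} For every $a\ge0$,
\[
 \int_{\kappa_0}^1\frac a\kappa\,\mathbf 1_{\{a\le2\kappa\}}\frac{\dd\kappa}\kappa
 \le\min\Bigl\{\frac a{\kappa_0},2\Bigr\}.
\]
Let $U_r=\{y\in B_3:d(y,r)>r\}$. We use the first bound outside $U_r$ and the second
on $U_r$ to get
\[
 \int_{\kappa_0}^1\frac{S(\kappa)}\kappa\frac{\dd\kappa}\kappa
 \lesssim\frac R{\kappa_0}\N+\int_0^1\Bigl(\int_{U_r}u\Bigr)\frac{\dd r}r .
\]
Chebyshev's inequality gives $|U_r|\le r^{-1}\int_{B_3}d(y,r)\dd y\lesssim r\N$. Hence
\[
 \int_{U_r}u\le\int_{B_3\cap\{u>r^{-1/2}\}}u+Cr^{1/2}\N .
\]
By Fubini's theorem and \eqref{ent}, we conclude that
\[
 \int_{\kappa_0}^1\frac{S(\kappa)}\kappa\frac{\dd\kappa}\kappa
 \lesssim\N+\int_{B_3}u\ln(1+u)\lesssim\Theta+\N+\Lambda^2 .
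\]

Now integrate \eqref{claim} against $\dd\kappa/\kappa$, insert the result in
\eqref{ThetaI}, and take the supremum over $x_0$. Since $\N^2/R\le\kappa_0^2\N$, this
yields
\[
 \Theta\le\frac C{\ln(1/\kappa_0)}(\Theta+\N)+C\Lambda^2 .
\]
Choosing $\kappa_0$ small in terms of $\eta$, and $\varepsilon(\eta)=\kappa_0^4$, finishes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
The assumption on $\N(R)$ gives $m\le C_R$. If $\varepsilon_0\le\varepsilon(\frac12)$,
then \eqref{ED} follows from Lemma~\ref{lem:key}, \eqref{ent} and \eqref{Lam} by covering
$\Omega$ with balls of radius $R$.

For \eqref{REG}, let $\rho\le R_0$ and $\N(\rho)\le\varepsilon(\eta)$. Combining
\eqref{monM} with Lemma~\ref{lem:key} and \eqref{defN} gives
\[
 \N(\theta\rho)\le C\theta^{1/2}\N(\rho)
   +C_\theta\bigl((\eta+\rho)\N(\rho)+\rho\Lambda^2\bigr).
\]
Choose first $\theta$, and then $\eta$ and $R_0$, so small that
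\[
 \N(\theta\rho)\le\theta^{1/4}\N(\rho)+C\rho\Lambda^2 .
\]
By \eqref{Lam}, $R\Lambda^2\lesssim\varepsilon_0$. If $\varepsilon_0$ is small enough,
induction therefore shows that
$\N(\theta^jR)\le C\varepsilon_0\theta^{j/4}\le\varepsilon(\eta)$ for all $j\ge0$.
Thus $d(r)\lesssim(r/R)^{1/4}$ for $r\le R$, and \eqref{green} yields
\[
 \|v\|_\infty\lesssim\int_0^Rd(r)\frac{\dd r}r+\frac mR+\Lambda\le C_R .
\]
The function $\psi=\sqrt u\,e^{-v/2}$ satisfies $\nabla\psi=\frac12e^{-v/2}g$. It is
therefore bounded in $H^1\subset L^6$, so $u$ is bounded in $L^3$. Elliptic regularity
bounds $v$ in $H^2$. Finally, $2\nabla\sqrt u=g+\sqrt u\,\nabla v$ is bounded in $L^2$.
\end{proof}

\section{Blow-up and recovery of smoothness}

We use the standard local theory of \eqref{KS}. It follows from the contraction
principle in $C([0,t];\Y)$ and the semigroup estimates of \cite[Lemma~1.3]{W10},
which give the integrable singularity $t^{-7/8}$ in both Duhamel terms.

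The map $\Phi$ is a continuous local semiflow on $\X_m$, with existence time
uniform on bounded sets. Solutions belong to $\mathcal S$ for $t>0$. Bounds and
convergence in $C([a,b];\Y)$ imply the same in every $C^l(\bar\Omega\times[a',b])$
with $a'>a$. If $\Tm<\infty$, then $\limsup_{t\nearrow\Tm}\|u(t)\|_2=\infty$.
Note that $\F$ is continuous on $\X_m$, and that the pairs satisfying \eqref{REG}
form a precompact subset of $\Y$.

Since $u_t=\dv(\sqrt u\,g)$ and $\|v_t\|_2^2+\|g\|_2^2=\D$, we have
\begin{equation}\label{move}
 \Bigl|\int_\Omega\varphi\,(u(t)-u_0)\Bigr|
 \le\sqrt m\,\|\nabla\varphi\|_\infty\int_0^t\sqrt\D,
 \qquad\|v(t)-v_0\|_2\le\int_0^t\sqrt\D .
\end{equation}

\subsection{The recovery estimate}\label{sec:recovery}

A \emph{reference family} is a set $\K\subset\mathcal S\cap\X_m$ that is compact in
$C^2(\bar\Omega)^2$. The next result improves a rough bound on the signal at one
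time to closeness in $\Y$, uniformly in the size of the datum in $\Y$.

\begin{proposition}\label{prop:rec}
For every reference family $\K$ there is $K>0$ such that, for each $\eta>0$, the
following holds for all sufficiently small $\delta>0$. Let
$\hat z=(\hat u,\hat v)\in\K$, and let $z\in\X_m$ satisfy
\begin{equation}\label{near}
 \|z-\hat z\|_{L^1\times L^2}\le\delta,\qquad\F(z)\le\F(\hat z)+\delta .
\end{equation}
If $\Tm(z)>\delta$ and $\|v(\delta)-\hat v\|_\infty\le1$, then
\begin{gather}
 \F(\Phi_\delta z)\ge\F(\hat z)-K\delta,\qquad
 \|\Phi_\delta z-\hat z\|_\Y\le\eta,\label{rec1}\\
 \int_0^\delta\Bigl(\D+\|v\|_{H^1}^2+\int_\Omega u\ln(1+u)\Bigr)\dd t\le C(\K).
 \label{rec2}
\end{gather}
\end{proposition}

\begin{proof}
Constants in this proof depend only on $\K$ and $\Omega$. For $(u,v)\in\X_m$ put
$\phi=v-\hat v$ and $H=\int_\Omega\bigl(u\ln(u/\hat u)-u+\hat u\bigr)\ge0$. Expanding $\F$ gives
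\begin{equation}\label{expand}
\begin{split}
 \F(u,v)-\F(\hat z)={}&\int_\Omega(\ln\hat u-\hat v)(u-\hat u)
   +\int_\Omega(A\hat v-\hat u)\phi\\
 &+H-\int_\Omega(u-\hat u)\phi+\frac12\|\phi\|_{H^1}^2 .
\end{split}
\end{equation}
By Young's inequality,
$\int(u-\hat u)\phi\le H+\int\hat u(e^\phi-1-\phi)$. The last integral is at most
$C\|\phi\|_2^2$ if $\|\phi\|_\infty\le1$.

Let $Q=\int_0^\delta\D$, so that $\int_0^\delta\sqrt\D\le\sqrt{\delta Q}$. We apply
\eqref{expand} at time $\delta$ and use \eqref{move} and \eqref{near} to find
\[
 Q-\delta\le\F(\hat z)-\F(\Phi_\delta z)
 \le C\bigl(\delta+\sqrt{\delta Q}\bigr)+C(\delta^2+\delta Q).
\]
For small $\delta$ this gives $Q\le K\delta$ and the first inequality in \eqref{rec1},
with $K$ depending only on $\K$.

Test \eqref{move} with a cutoff of $B_r(x)$. For $t\le\delta$ and $r\le1$ we obtain
$\int_{B_r(x)}u(t)\le C(r^3+\delta/r)$, and therefore
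\[
 \N(R)\le C\bigl(R^{1/2}+\delta R^{-2}\bigr)\quad\text{for }t\in(0,\delta],\ R\le1 .
\]
Fix $R\le R_0$ with $CR^{1/2}\le\varepsilon_0/2$ and $R(m^2+K)\le\varepsilon_0$.
For small $\delta$ we then have $\N(R)\le\varepsilon_0$ on $(0,\delta]$, and integrating
\eqref{ED} proves \eqref{rec2}.

There is $t'\in(0,\delta]$ with $\D(t')\le K$. By \eqref{REG}, $\Phi_{t'}z$ lies in a
compact subset of $\Y$ that depends only on $\K$. Consider any sequence of such
solutions with $\delta\to0$ and $\hat z\to\hat z_\infty\in\K$. By \eqref{move} and
\eqref{near}, $\Phi_{t'}z\to\hat z_\infty$ in distributions, hence in $\Y$. Continuity
of the semiflow gives $\Phi_\delta z\to\hat z_\infty$ in $\Y$. This proves the second
inequality in \eqref{rec1}.
\end{proof}

\subsection{Concentrating perturbations}\label{sec:pert}

Fix $x_0\in\Omega$ and a nonnegative $\omega\in C_c^\infty(\mathbb R^3)$ with integral one.
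For small $\rho>0$ let $L=\ln(1/\rho)$ and
\[
 w_\rho=\rho^{-3}\omega\Bigl(\frac{x-x_0}\rho\Bigr)-\frac1{|\Omega|},\qquad
 \pi_\rho=\rho L^2\,(w_\rho,A^{-1}w_\rho),\qquad\delta(\rho)=\rho L^{7/2}.
\]
Along the segment from $\hat z$ to $\hat z+\pi_\rho$, the energy rises by much less than
$\delta(\rho)$ and ends much more than $\delta(\rho)$ below its initial value.

\begin{lemma}\label{lem:pert}
Let $\K$ be a reference family, $p<\frac32$ and $q<3$. For small $\rho$, the set
$\{\hat z+s\pi_\rho:\hat z\in\K,\ s\in[0,1]\}$ is a reference family. As $\rho\to0$, we have
$\pi_\rho\to0$ in $L^p\times W^{1,q}$ and
$\|\pi_\rho\|_{L^1\times L^2}=o(\delta(\rho))$. Moreover, uniformly in $\hat z$ and $s$,
\[
 -C\rho L^4\le\F(\hat z+s\pi_\rho)-\F(\hat z)\le o(\delta(\rho)),\qquad
 \frac{\F(\hat z+\pi_\rho)-\F(\hat z)}{\delta(\rho)}\to-\infty .
\]
\end{lemma}

\begin{proof}
Both $w_\rho$ and $A^{-1}w_\rho$ are at least $-1/|\Omega|$, and $\int w_\rho=0$. This proves
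the first assertion. We may assume $q>\frac32$. By \eqref{green},
\[
 \|w_\rho\|_p\le C\rho^{3/p-3},\qquad
 \|A^{-1}w_\rho\|_{W^{1,q}}\le C\rho^{3/q-2},\qquad
 \|w_\rho\|_1+\|A^{-1}w_\rho\|_2\le C,
\]
which gives the assertions on $\pi_\rho$. In \eqref{expand}, the linear terms are
$O(\rho L^2)$. The entropy term satisfies $0\le H\le C\rho L^3$, because $u\le\rho^{-3}$ for
small $\rho$. The last two terms add up to
$-\frac12s^2\rho^2L^4\int w_\rho A^{-1}w_\rho$. Since
$G(x,y)=(4\pi|x-y|)^{-1}+O(1)$ near $x_0$, this integral is comparable to $1/\rho$.
\end{proof}

\subsection{The threshold argument and its consequences}\label{sec:threshold}

We superpose $k$ perturbations at widely separated scales and bring all of them
to their thresholds at once. We use the Poincar\'e--Miranda theorem \cite{Mir}:
if $h_1,\dots,h_k$ are continuous on $[0,1]^k$, with $h_i\ge0$ on $\{s_i=0\}$ and
$h_i\le0$ on $\{s_i=1\}$, then they have a common zero.

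\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: choice of scales.} Let $\K_k=\{\bar z\}$. For $i=k,k-1,\dots,1$ in turn, let
$K_i$ be the constant of Proposition~\ref{prop:rec} for $\K_i$. Choose
$\eta_i,\sigma_i>0$ so small that
\begin{equation}\label{Ai}
\begin{minipage}{0.85\textwidth}
solutions starting within distance $\eta_i$ in $\Y$ of some $(\hat u,\hat v)\in\K_i$
exist on $[0,\sigma_i]$, are uniformly bounded in $\Y$ there, and satisfy
$\|v(t)-\hat v\|_\infty\le\frac12$ there.
\end{minipage}
\end{equation}
For $i<k$ we also require $\eta_i\le\eta_{i+1}$ and $\sigma_i<\delta_{i+1}$. Then choose
$\rho_i$ small and set
\[
 \delta_i=\delta(\rho_i),\qquad\pi^i=\pi_{\rho_i},\qquad
 \K_{i-1}=\{\hat z+s\pi^i:\hat z\in\K_i,\ s\in[0,1]\}.
\]
We take $\rho_i$ so small that $2\delta_i<\min\{\sigma_i,\varepsilon\}$, that
$\|\pi^i\|_{L^p\times W^{1,q}}<\varepsilon/k$, and that Proposition~\ref{prop:rec} applies
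with $(\K_i,\eta_i,\delta_i)$.

For $s\in[0,1]^k$ write
\[
 z_i(s)=\bar z+\sum_{j>i}s_j\pi^j\in\K_i,\qquad z(s)=z_0(s).
\]
By Lemma~\ref{lem:pert}, we can make the effect of each $\pi^j$ on the energy and on the
$L^1\times L^2$ norm smaller than $\delta_i/(2k)$ for all $i>j$. The same lemma, applied to
$\pi^i$, then ensures that
\begin{gather}
 \|z(s)-z_i(s)\|_{L^1\times L^2}\le\delta_i,\qquad
 \F(z(s))\le\F(z_i(s))+\delta_i,\label{c1}\\
 \F(z(s))<\F(z_i(s))-K_i\delta_i\quad\text{if }s_i=1.\label{c2}
\end{gather}

At the first stage we make one more requirement on $\eta_k$ and $\delta_k$, which is
possible by continuous dependence. Solutions that are within $\eta_k$ of $\bar z$ at time
$\delta_k$ exist beyond $T$, are uniformly bounded in $\Y$ on $[\delta_k,T]$, and are within
$\varepsilon/2$ of $\Phi_t\bar z$ in $C^2$ for $t\in[\varepsilon,T]$.

\emph{Step 2: the admissible parameters.} Let $\sigma_0=0$ and $\mathcal G_0=[0,1]^k$.
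For $i\ge1$ let $\mathcal G_i$ consist of all $s$ such that $\Tm(z(s))>\delta_i$ and the
signal components of $\Phi_{\delta_i}z(s)$ and $z_i(s)$ differ by less than $1$ in
$L^\infty$. This set is relatively open. By \eqref{c1} and Proposition~\ref{prop:rec},
\begin{equation}\label{back}
 \|\Phi_{\delta_i}z(s)-z_i(s)\|_\Y\le\eta_i\quad\text{for }s\in\mathcal G_i .
\end{equation}
By \eqref{Ai}, the two signals therefore differ by at most $\frac12$, and the solution
exists and is uniformly bounded in $\Y$ on $[\delta_i,\delta_i+\sigma_i]$.

Define a function on $\mathcal G_{i-1}$ by
\[
 h_i(s)=\Bigl(\max_{\sigma_{i-1}\le t\le\delta_i}\|\Phi_tz(s)\|_\Y\Bigr)^{-1}
 \quad\text{if }s\in\mathcal G_i,\qquad h_i(s)=0\quad\text{otherwise}.
\]
It has three properties.

First, $h_i$ is continuous on $\mathcal G_{i-1}$. This is clear at points of $\mathcal G_i$.
Suppose that $s^n\to s\in\mathcal G_{i-1}$ with $h_i(s^n)\ge c>0$. We have
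$\Tm(z(s))>\sigma_{i-1}$. By continuous dependence, $\|\Phi_tz(s)\|_\Y\le1/c$ for all
$t\in[\sigma_{i-1},\delta_i]$ at which the solution exists. Hence $\Tm(z(s))>\delta_i$.
The bound $\frac12$ on the difference of the signals passes to the limit, so
$s\in\mathcal G_i$. This proves continuity at the remaining points.

Second, $h_i=0$ when $s_i=1$. Indeed, \eqref{c2} and the monotonicity of $\F$ are
incompatible with \eqref{rec1}, so $s\notin\mathcal G_i$.

Third, $h_i\ge c>0$ on $\mathcal G_{i-1}\cap\{s_i=0\}$. For such $s$ we have
$z_{i-1}(s)=z_i(s)$. If $i=1$, we apply \eqref{Ai} from time $0$. If $i>1$, then
\eqref{back} puts $\Phi_{\delta_{i-1}}z(s)$ within $\eta_{i-1}\le\eta_i$ of
$z_i(s)\in\K_i$, and we apply \eqref{Ai} from time $\delta_{i-1}$.

\emph{Step 3: simultaneous thresholds.} Fix an integer $n>1/c$, where $c$ works for all $i$.
Define inductively
\[
 E_0=[0,1]^k,\qquad E_i=\{s\in E_{i-1}:h_i(s)=1/n\}\subset\mathcal G_i .
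\]
These sets are compact. The function $h_i-1/n$ is continuous on $E_{i-1}$, positive where
$s_i=0$, and negative where $s_i=1$. By Tietze's theorem, extend it first to these two faces,
preserving the weak signs, and then to the cube. The extensions have a common zero $s^n$, and
induction on $i$ shows that $s^n\in E_k$.

The solutions $z^n(t)=\Phi_tz(s^n)$ thus exist on $[0,T]$ and satisfy
\begin{equation}\label{large}
 \max_{\sigma_{i-1}\le t\le\delta_i}\|z^n(t)\|_\Y=n\quad\text{for }i=1,\dots,k .
\end{equation}
They are bounded in every $C^l$ on $[2\delta_i,\sigma_i]$ for $i<k$, and on $[2\delta_k,T]$.
They also satisfy \eqref{rec2} with $\delta=\delta_k$.

\emph{Step 4: passage to the limit.} Along a subsequence, $s^n\to s^*$, and $z^n$ converges
smoothly on the intervals just listed. By Lemma~\ref{lem:weak} it converges on $[0,T]$ to a
weak solution $(u,v)$ with datum $z=z(s^*)$. Set $t_i=2\delta_i$. Then (ii) and (iii) hold,
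once we know that $\Tm(z)<T$.

Let $\zeta_i=\lim_nz^n(\sigma_{i-1})$ in $\Y$, so that $\zeta_1=z$, and put
$T_i=\sigma_{i-1}+\Tm(\zeta_i)$. If $T_i>\delta_i$, continuous dependence would contradict
\eqref{large}. Hence $T_i\le\delta_i<t_i$. Continuous dependence also shows that
$(u,v)(t)=\Phi_{t-\sigma_{i-1}}\zeta_i$ for $t\in[\sigma_{i-1},T_i)$. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
On the Neumann mode with eigenvalue $\mu>0$, the linearization at $c_m$ has trace $-2\mu-1$
and determinant $\mu(\mu+1-m/|\Omega|)>0$. On the constant mode, the perturbation of $u$
vanishes and that of $v$ decays. By linearized stability \cite[Theorem~5.1.1]{Henry}, $c_m$
attracts a $C^2$ neighborhood of itself within $\mathcal S\cap\X_m$. Apply
Theorem~\ref{thm:main} with $\bar z=c_m$, $T=1$ and small $\varepsilon$. At time $1$, both the
weak solution and its classical approximations lie in this neighborhood.
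\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By \cite[Theorem~2.1]{W10} there is $\varepsilon_1=\varepsilon_1(\Omega)>0$ such that all
data in
\[
 \mathcal U=\{(u,v)\in\X_m:\|u\|_2<\varepsilon_1,\ \|\nabla v\|_4<\varepsilon_1\}
\]
have global solutions converging to $c_m$. For small $m$ we have $c_m\in\mathcal U$.
Thus $\mathcal B_m$ consists of the data whose solutions enter $\mathcal U$, and it is open.
It contains no datum with energy below $\F(c_m)$, and such data exist by
Lemma~\ref{lem:pert}. Since $\X_m$ is convex, the boundary of $\mathcal B_m$ is nonempty.

For small $m$, every pair in $\mathcal S\cap\X_m$ satisfies
$\N(R_0)\le m/R_0\le\varepsilon_0$. If also $\D\le m^2$, then \eqref{REG} holds with $R=R_0$,
and $\|v\|_2\le Cm$. Interpolation gives
\[
 \|u\|_2\le m^{1/4}\|u\|_3^{3/4}\le Cm^{1/4},\qquad
 \|\nabla v\|_4\le C\|v\|_2^{1/8}\|v\|_{H^2}^{7/8}\le Cm^{1/8}.
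\]
For small $m_0$, all such pairs therefore lie in a compact subset of $\mathcal U$.

Let $z^n\in\mathcal B_m$ converge to a boundary point $z$. The energies of these solutions stay
above $\F(c_m)$. By continuous dependence, so does that of $\Phi_tz$ for $t<\Tm(z)$.
If $\Tm(z)>t_*$, the energy identity gives a time with $\D\le m^2$. Then $z\in\mathcal B_m$,
which is impossible because $\mathcal B_m$ is open. Hence $\Tm(z)\le t_*$.

Likewise, for large $n$ there is $\tau_n\in(0,t_*]$ with $\D(\Phi_{\tau_n}z^n)\le m^2$.
Along a subsequence, $\tau_n\to\tau$ and $\Phi_{\tau_n}z^n\to\zeta\in\mathcal U$ in $\Y$.
Consequently $\Phi_tz^n\to\Phi_{t-\tau}\zeta$ for every $t>\tau$. On $[0,t_*+1]$, the energy
identity and \eqref{ED} verify the hypothesis of Lemma~\ref{lem:weak}. The limit is a weak
solution that equals $\Phi_tz$ for $t<\Tm(z)$ and $\Phi_{t-\tau}\zeta$ for $t>\tau$.
\end{proof}

\appendix

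\section{Weak limits of classical solutions}\label{app}

\begin{lemma}\label{lem:weak}
Let $(u^n,v^n)$ be classical solutions on $(0,T]$ whose data converge in $\X_m$, and suppose that
\[
 \sup_n\int_0^T\Bigl(\D(u^n,v^n)+\|v^n\|_{H^1}^2+\int_\Omega u^n\ln(1+u^n)\Bigr)\dd t<\infty .
\]
Then a subsequence converges in $L^1\times L^2$ on $\Omega\times(0,T)$ to a weak solution with
the limiting datum.
\end{lemma}

\begin{proof}
The signals are bounded in $H^1(\Omega\times(0,T))$. Along a subsequence they converge weakly
in this space and strongly in $L^2$. The functions $g^n$ from \eqref{fg} converge weakly in
$L^2$ to some $g$.

By \eqref{gradW}, $\ln(1+u^n)$ is bounded in $L^2(0,T;H^1)$. Hence so is $\min\{u^n,M\}$ for each
fixed $M\ge2$. The entropy bound gives $\|u^n-\min\{u^n,M\}\|_{L^1}\le C/\ln M$. For the Neumann
heat semigroup it follows that
\[
 \|u^n-e^{h\Delta}u^n\|_{L^1(\Omega\times(0,T))}\le\frac C{\ln M}+C_M\sqrt h .
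\]
For fixed $h>0$, the sequence $e^{h\Delta}u^n$ is bounded in $C^1(\bar\Omega)$ and, by
\eqref{move} applied from an arbitrary starting time, equicontinuous in $t$. It is therefore
precompact in $C(\bar\Omega\times[0,T])$. Thus $u^n$ is precompact in $L^1$, and we may assume
that $u^n\to u$ in $L^1$ and almost everywhere.

Then $\sqrt{u^n}\to\sqrt u$ in $L^2$, so $\sqrt{u^n}\,g^n\rightharpoonup\sqrt u\,g$ in $L^1$.
The coefficients $u^n/(1+u^n)$ and $\sqrt{u^n}/(1+u^n)$ converge boundedly almost everywhere,
so the identity in \eqref{gradW} passes to the limit. It states that
$\nabla u-u\nabla v=\sqrt u\,g$. Both integral identities now follow from those for $(u^n,v^n)$.
\end{proof}

\end{document}
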